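# Polynomial-time computation of accessory parameters and Fuchsian groups of algebraic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every hyperbolic algebraic curve is a quotient of the unit disc by a Fuchsian group. Finding this group, or the accessory parameters of the associated differential equation, is a problem that goes back to Klein and Poincaré. Existing high-precision methods treat special families or need a good initial guess, while general mesh-based methods converge only algebraically. We give a deterministic algorithm that computes the hyperbolic metric, the uniformizing equation and generators of the group to $N$ bits, in time polynomial in $N$ and the length of the input. The curve may have any genus and any number of cusps and elliptic points. The algorithm expresses the Ahlfors–Schwarz lemma as a convex program of polynomial dimension, with a convex boundary inequality in place of each singular point.

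**Keywords:** Uniformization, accessory parameters, Liouville equation, ellipsoid method, bit complexity

**AMS subject classifications (2020):** 30F10, 30F35, 65E10, 68Q25

## 1 Introduction

Let $X$ be the compact Riemann surface, of genus $g$, of an irreducible equation
$$P(z,w)=0. \tag{1}$$
Let finitely many points $p\in X$ carry orders $m_p\in\{1,2,\dots,\infty\}$ such that
$$2g-2+\sum_p(1-1/m_p)>0, \tag{2}$$
and let $X^\circ$ be $X$ without the points of order $\infty$. The uniformization theorem provides a Fuchsian group $\Gamma$ and a quotient map $\Pi\colon\mathbb D\to\mathbb D/\Gamma=X^\circ$, branched to order $m_p$ over $p$. Each local inverse $f$ of $\Pi$ is a ratio of two solutions of
$$y''+\tfrac12Qy=0,\qquad Q=\Bigl(\frac{f''}{f'}\Bigr)'-\frac12\Bigl(\frac{f''}{f'}\Bigr)^2, \tag{3}$$
where derivatives are taken with respect to $z$. The coefficient $Q$ is a rational function on $X$, but in general local data do not determine it. On the sphere, for example,
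$$Q(z)=\sum_b\Bigl(\frac{1-m_b^{-2}}{2(z-b)^2}+\frac{\mu_b}{z-b}\Bigr), \tag{4}$$
where $b$ runs over the finite marked points. Finding the numbers $\mu_b$ is the **accessory parameter problem** [19, 6]. Finding $\Gamma$ from (1) is the **uniformization problem** for algebraic curves [22].

Three kinds of numerical methods have been developed. The first adjusts the accessory parameters until the monodromy of (3) is real [16, 7, 15], or until a solution becomes modular [6]. It gives many digits for four-punctured spheres and tori with one marked point. However, it needs a starting value near the solution, and real monodromy alone does not identify the uniformizing equation [11]. The second kind exploits special structure: Myrberg's iteration for hyperelliptic curves [21], symmetries in genus two [23], or classical conformal blocks for four punctures [13]. The third discretizes the hyperbolic metric on a mesh. It applies in every genus, but its error bounds are proportional to a power of the mesh size [24], so guaranteeing $N$ bits takes exponentially many unknowns.

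Complexity bounds are known for Riemann maps of simply connected planar domains [4, 5]. We are not aware of a polynomial bound for Fuchsian uniformization that is uniform in the surface, even for punctured spheres. In this paper, we prove such a bound for all curves over number fields and all signatures: **if the input has length $L$, then $Q$ and generators of $\Gamma$ can be computed to $N$ bits in $(L+N)^{O(1)}$ bit operations.** No initial guess is needed, and the branch points may be exponentially close to each other.

Our starting point is the characterization, due to Ahlfors [1] and Heins [14], of the hyperbolic metric as the largest metric $\mathrm e^u|dz|$ with $\Delta u\ge \mathrm e^{2u}$. This inequality is convex in $u$. Enclosing solutions by one-sided approximations goes back at least to Collatz [8], and optimization over polynomial subsolutions is familiar from optimal control [17]. To obtain a polynomial bound from it, we must address two difficulties.

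First, the density of the metric can vary exponentially over the surface. We therefore use the ellipsoid method, whose cost depends only on the logarithms of the stability constants.

Second, neighborhoods of the singular points have to be removed, and the obvious boundary condition is inadequate. To illustrate this, consider a cusp as a cylinder with axial coordinate $s$. The densities
$$\frac1s\qquad\text{and}\qquad\frac{1}{S\sin(s/S)}$$
both have curvature $-1$. Their ratio is bounded at $s=S$ and equals $1+s^2/(6S^2)+\cdots$ at fixed $s$. Thus boundary values that are correct up to a bounded factor would require a depth $S$ of order $2^{N/2}$. We instead impose a nonlinear inequality on the normal derivative, which is both convex and exponentially accurate.

The remaining sections proceed as follows. Section 2 derives local estimates for the metric from the theory of univalent functions. Section 3 sets up the convex program (Algorithm 1) and proves that it evaluates the metric in polynomial time (Theorem 10). Section 4 recovers the uniformizing equation (Theorem 12), the accessory parameters (Corollary 13) and the group (Theorem 14).

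**Notation.** We write $\mathbb D$ for the unit disc and $\partial=\partial/\partial z$. The operators $\nabla$ and $\Delta$ refer to the real and imaginary parts of $z$. The $C^2$ norm is the maximum modulus of all partial derivatives of order at most two. Computing to $N$ bits means producing a rational approximation with absolute error at most $2^{-N}$. Constants in $O(\cdot)$ and exponents in polynomial bounds are absolute.

## 2 Liouville's equation and univalent functions

We first specify the input. Polynomials are written densely and integers in binary.

**Assumption 1.** The input, of total length $L$, consists of:

- a number field $\mathbb Q(\vartheta)\subset\mathbb C$, given by the minimal polynomial of $\vartheta$ and an isolating rectangle;
- a polynomial $P\in\mathbb Q(\vartheta)[z,w]$, irreducible over $\mathbb C$, of degree $k\ge1$ in $w$;
- a squarefree polynomial $R\in\mathbb Z[z]$ whose zero set $B$ contains $0$ and all zeros of $\operatorname{Res}_w(P,P_w)$;
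- orders $m_p$ satisfying (2) for the points of $\Sigma:=z^{-1}(B\cup\{\infty\})\subset X$.

The condition on $R$ is no restriction. Given an integer polynomial that vanishes at the finite $z$-coordinates of the marked points, multiply it by $z$ and by the norm of the resultant, take the squarefree part, and give all new points order $1$. The sphere corresponds to $P=w$.

Put $Y=X\setminus\Sigma$ and $d(z)=\operatorname{dist}(z,B)$. Then $z\colon Y\to\mathbb C\setminus B$ is a connected $k$-sheeted covering. Standard root bounds [2, Ch. 10] give an integer $3\le\ell\le L^{O(1)}$ such that, for $r_0=2^{-\ell}$,
$$|b-b'|\ge4r_0,\qquad |b|\le1/(4r_0)\qquad(b,b'\in B,\ b\ne b').$$

For $p\in\Sigma$, put $\varrho=|z-z(p)|$ and $\sigma_p=1$ if $z(p)$ is finite. Otherwise put $\varrho=1/|z|$ and $\sigma_p=-1$. Let $W_p$ be the component of $\{\varrho<r_0\}\subset X$ containing $p$, and let $e_p\le k$ be the ramification index of $z$ at $p$. There is a conformal coordinate $t\colon W_p\to\mathbb D$ with $t^{e_p}=(z-z(p))/r_0$ or $t^{e_p}=1/(r_0z)$, respectively. In the input, $p$ is named by an algebraic point of $W_p\setminus\{p\}$.

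We use the uniformization theorem in the following form; see [10, Sec. IV.9], and [3, Sec. 10.4] for the area bound.

**Theorem 2 (Poincaré–Koebe).** *Under (2), there is a Fuchsian group $\Gamma$ with quotient map $\Pi\colon\mathbb D\to X^\circ$, which is an unbranched covering over $Y$. A small loop around $p\in\Sigma$ corresponds to a rotation of order $m_p$ about a point of $\Pi^{-1}(p)$ if $m_p<\infty$, and to a parabolic element if $m_p=\infty$. The hyperbolic area of $X^\circ$ is at least $\pi/21$.*

The hyperbolic metric on $Y$ is $\mathrm e^{u_*}|dz|$, where
$$u_*=\log\frac{2|f'|}{1-|f|^2},\qquad \Delta u_*=\mathrm e^{2u_*},\qquad Q=2\bigl(\partial^2u_*-(\partial u_*)^2\bigr). \tag{5}$$

For $x\in Y$ and $z_0=z(x)$, the disc $|z-z_0|<d(z_0)$ lifts to $Y$ through $x$. Choose a branch of $\Pi^{-1}$ on this lift and compose it with an automorphism of $\mathbb D$ to obtain a function $f_x$ of $z$ with $f_x(z_0)=0$ and $f_x'(z_0)>0$. It is univalent, because branches of $\Pi^{-1}$ are injective, and (5) holds with $f=f_x$.

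**Proposition 3.** *Let $x\in Y$, $z_0=z(x)$ and $d=d(z_0)$.*

*(a) We have $u_*(x)\le\log(2/d)$, $|\nabla u_*(x)|\le4/d$ and $|Q(x)|\le6/d^2$.*

*(b) The function $(\xi_1,\xi_2)\mapsto u_*(z_0+\xi_1+\mathrm i\xi_2)$ equals its Taylor series for $|\xi_1|,|\xi_2|<d/4$. Its coefficients of total degree $j\ge1$ have modulus at most $4(4/d)^j$.*

*(c) For $|z-z_0|\le d/2$, the function $F_x=\log(f_x'/f_x'(z_0))$ satisfies*
$$|F_x(z)|\le3,\qquad F_x(z)=2\sum_{j\ge1}\frac{\partial^ju_*(x)}{j!}(z-z_0)^j. \tag{6}$$

*Proof.* Translate $z_0$ to $0$ and drop the subscript $x$. Schwarz's lemma gives $|f(z)|\le|z|/d$ and $\mathrm e^{u_*(x)}=2f'(0)\le2/d$.

A univalent function on a disc of radius $r$ satisfies $|f''/f'|\le4/r$ at the center, and its Schwarzian derivative there has modulus at most $6/r^2$ [9]. This proves the bound on $Q$. It also gives $|F'(z)|\le4/(d-|z|)$, so $|F|\le4\log2<3$ for $|z|\le d/2$. Hence
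$$V(\zeta,\omega)=\tfrac12F(\zeta)+\tfrac12\overline{F(\bar\omega)}-\log\bigl(1-f(\zeta)\overline{f(\bar\omega)}\bigr)$$
is holomorphic and bounded by $3+\log(4/3)<4$ for $|\zeta|,|\omega|\le d/2$.

By (5), $u_*(z)-u_*(x)=V(z,\bar z)$. Cauchy's estimates for $V(\xi_1+\mathrm i\xi_2,\xi_1-\mathrm i\xi_2)$ prove (b). Finally, $V(\zeta,0)=F(\zeta)/2$ proves (6) and shows that $|\nabla u_*(x)|=|F'(0)|\le4/d$. ∎

Near a point of $\Sigma$, the metric is almost rotationally symmetric, and symmetric solutions of Liouville's equation have a first integral. This motivates the following operator on $W_p\setminus\{p\}$:
$$\mathcal Bu=\sqrt{\beta_p^2+\varrho^{2\sigma_p}\mathrm e^{2u}}-\varrho\,\partial_\varrho u-\sigma_p,\qquad \beta_p=\frac1{e_pm_p}. \tag{7}$$
It is convex in $u$, and it covers regular points, elliptic points and cusps alike.

**Proposition 4.** *There is an absolute constant $C_0\ge1$ such that*
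$$|\mathcal Bu_*|\le C_0|t|\qquad\text{for }0<|t|\le1/2.$$
*For $0<t_1<1$, the hyperbolic area of $\{0<|t|<t_1\}\subset W_p$ is at most $2\pi/\log(1/t_1)$.*

*Proof.* The stabilizer $\Gamma_p$ of a component of $\Pi^{-1}(W_p\setminus\{p\})$ is generated by the rotation or parabolic element of Theorem 2. Thus $W_p\setminus\{p\}$ embeds in $\mathbb D/\Gamma_p$, preserving the metric. This quotient is a disc or a punctured disc, with a coordinate $q$ in which the metric is
$$\frac{\alpha\,|dq|}{|q|\sinh(\alpha s)},\qquad s=\log\frac1{|q|},\quad\alpha=\frac1{m_p}. \tag{8}$$
For $\alpha=0$, all expressions are understood as limits. The embedding extends to a univalent function $q(t)$ from $\mathbb D$ to $\mathbb D$ with $q(0)=0$. In particular, $|q|\le|t|$. Since $\alpha/\sinh(\alpha s)\le1/s$, integration over $|q|<t_1$ gives the area bound.

Put $G(t)=tq'(t)/q(t)$. This function has no zeros, and $G(0)=1$. By compactness of the class of normalized univalent functions,
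$$|G-1|+|tG'/G|=O(|t|)\qquad(|t|\le1/2). \tag{9}$$
Define
$$\kappa_1=\frac{\alpha\coth(\alpha s)}{e_p},\qquad\kappa_2=\frac{\alpha}{e_p\sinh(\alpha s)}.$$
Then $\kappa_1^2=\beta_p^2+\kappa_2^2$ and $\kappa_2\le\kappa_1\le\coth s\le5/3$.

Let $v=u_*+\sigma_p\log\varrho$. Since $|dz|=\varrho^{\sigma_p}e_p|dt/t|$, formula (8) gives $\mathrm e^v=\kappa_2|G|$. Using $\varrho\partial_\varrho s=-\operatorname{Re}G/e_p$, we obtain
$$\varrho\partial_\varrho v=\kappa_1\operatorname{Re}G+\operatorname{Re}(tG'/G)/e_p.$$
By (9), both this quantity and $\sqrt{\beta_p^2+\mathrm e^{2v}}$ equal $\kappa_1+O(|t|)$. Subtracting the former from the latter gives $\mathcal Bu_*$. ∎

## 3 Computation of the hyperbolic metric

For an integer $S\ge S_0:=\ell+200k|\Sigma|$, define
$$\Omega_S=\{z: d(z)\ge2^{-S},\ |z|\le2^S\},\qquad Y_S=z^{-1}(\Omega_S).$$
The compact surface $Y_S$ is a deformation retract of $Y$, so it is connected. It has one boundary circle in each $W_p$. On that circle, $\varrho=2^{-S}$, $|t|\le2^{-(S-\ell)/k}$, and $\varrho\partial_\varrho$ points into $Y_S$.

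We need two algorithmic results. The first comes from cylindrical algebraic decomposition [20, 2]. The second is [12, Cor. 4.2.7].

**Theorem 5.** *Fix the number of real variables. Given a Boolean combination of sign conditions on polynomials with rational coefficients, one can do the following in polynomial time: list the realizable sign patterns, describe each connected component of the solution set semialgebraically, and find in each component a point with algebraic coordinates of polynomial degree and bit size.*

**Theorem 6 (Grötschel–Lovász–Schrijver).** *Let $\mathcal C\subset\mathbb R^M$ be a convex body in a ball of known radius about the origin. Suppose that an oracle, given rational $y$ and $\epsilon'>0$, either asserts that $\operatorname{dist}(y,\mathcal C)\le\epsilon'$ or returns a rational $\gamma$ with $\|\gamma\|_\infty=1$ and $\gamma\cdot(c-y)\le\epsilon'$ for all $c\in\mathcal C$. Let a rational linear form $\Lambda$ and a rational $\epsilon>0$ be given, and suppose that $\mathcal C$ contains a ball of radius $\epsilon$ about some unknown point $c^0$. Then one can find, in oracle-polynomial time, a rational $y$ with*
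$$\operatorname{dist}(y,\mathcal C)\le\epsilon,\qquad\Lambda(y)\ge\Lambda(c^0)-\epsilon.$$

Whenever we apply Theorem 5, the algebraic numbers $\vartheta$ and $b\in B$ are treated as additional variables, with one $b$ at a time. The number of variables is therefore bounded. In particular, the sets $W_p\setminus\{p\}$ and the indices $e_p$ can be computed in polynomial time.

### 3.1 An atlas of polynomial size

A **chart** $a$ is a lift $D_a\subset Y$ of an open disc in $\mathbb C\setminus B$ with dyadic center $z_a$ and dyadic radius $r_a$. Its center is denoted by $x_a$. Two charts are **adjacent** if they intersect.

**Proposition 7.** *In time $(L+S)^{O(1)}$, one can compute a set $\mathcal A_S\supset\mathcal A_{S_0}$ of $O(k|B|S)$ charts and its adjacency graph, with the following properties.*

*(a) We have $100r_a\le d(z_a)\le201r_a$ and $r_a\ge2^{-S}/201$.*

*(b) The concentric charts of radii $r_a/2$ cover $Y_S$, and the adjacency graph is connected.*

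*(c) On every chart, $|u_*|\le K_S:=2S_0+|\mathcal A_S|$.*

*Proof.* Start with the square $[-2^S,2^S]^2$. Discard a square if it misses $\Omega_S$. Otherwise, split it into four if its center has distance less than $200$ times its side length from $B$, and keep it if not. The initial square is split because $0\in B$.

At each level, only $O(|B|)$ squares are split. A split square of side $h$ meets $\Omega_S$, so $2^{-S}\le201h$. There are thus $O(S)$ levels and $O(|B|S)$ squares in total.

For each kept square of side $h$, take the concentric disc of radius $2h$ and its $k$ lifts. Its center $z_a$ satisfies $d(z_a)\ge200h$. Since its parent was split, $d(z_a)\le401h$ and $2h\ge2^{-S}/201$. This proves (a).

The square lies in the disc of half the radius. Every chart meets the connected set $Y_S$, so (b) follows. The dyadic grids for different $S$ agree, and squares with a corner at $0$ are split whenever they meet $\Omega_S$. Hence $\mathcal A_{S_0}\subset\mathcal A_S$. All tests, lifts and adjacencies are computable by Theorem 5.

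By Proposition 4, the hyperbolic area of $Y\setminus Y_{S_0}$ is at most
$$\frac{2\pi k|\Sigma|}{(S_0-\ell)\log2}<\frac\pi{42}.$$
Thus $Y_{S_0}$ has hyperbolic area at least $\pi/42$, while its Euclidean area is at most $k\pi4^{S_0}$. At some point $x_1\in Y_{S_0}$, we therefore have $\mathrm e^{2u_*(x_1)}\ge4^{-S_0}/(42k)$. Together with Proposition 3(a), this gives $|u_*(x_1)|\le2S_0$. By the gradient bound in that proposition, $u_*$ oscillates by at most $8/99$ on each chart. Following a simple path in the adjacency graph proves (c). ∎

### 3.2 A comparison principle on the truncated surface

Put $\lambda=2^{-(3K_{S_0}+2\ell+8)}$. This number does not depend on $S$, and $\log(1/\lambda)\le L^{O(1)}$. Given $0<\delta\le1/2$, we put $\tau=\lambda\delta$ and require
$$S\ge S_0,\qquad C_0\,2^{-(S-\ell)/k}\le\tau. \tag{10}$$
By Proposition 4, we then have $|\mathcal Bu_*|\le\tau$ on the boundary of $Y_S$.

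**Proposition 8.** *Assume (10). If $u\in C^2(Y_S)$ satisfies $\Delta u\ge\mathrm e^{2u}$ in $Y_S$ and $\mathcal Bu\le2\tau$ on its boundary, then*
$$u\le u_*+(S+1)\delta.$$

*Proof.* Choose a smooth function $h$ on $\mathbb R$ with $h=0$ on $(-\infty,1]$, $h'=1$ on $[2,\infty)$, and $0\le h''\le2$. Define $\psi=h(\log(r_0/\varrho))$ on each $W_p\setminus\{p\}$, and $\psi=0$ elsewhere. Then $0\le\psi\le S$ on $Y_S$, and $\varrho\partial_\varrho\psi=-1$ on its boundary.

The Laplacian $\Delta\psi=\varrho^{-2\sigma_p}h''$ is supported in $Y_{S_0}$ and is at most $128\cdot4^\ell$. Proposition 7(c), applied with $S_0$, gives $4\tau\Delta\psi\le2\delta\mathrm e^{2u_*}$. Consequently, $u^+=u_*+\delta+4\tau\psi$ satisfies
$$\Delta u^+\le(1+2\delta)\mathrm e^{2u_*}\le\mathrm e^{2u^+}$$
in $Y_S$, and $\mathcal Bu^+\ge\mathcal Bu_*+4\tau\ge3\tau$ on the boundary.

Suppose that $u-u^+$ has a positive maximum. At an interior maximum, $\Delta u\le\Delta u^+\le\mathrm e^{2u^+}<\mathrm e^{2u}$, a contradiction. At a boundary maximum, $\varrho\partial_\varrho(u-u^+)\le0$. Then $\mathcal Bu\ge\mathcal Bu^+\ge3\tau$, again a contradiction. Hence $u\le u^+$, and the claim follows from $4\tau\le\delta$. ∎

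**Remark 1.** The density on $Y_S$ can be exponentially small in $S$. A stability estimate involving its minimum could cancel the gain in Proposition 4. The barrier $\psi$ avoids this because its Laplacian is supported in the fixed set $Y_{S_0}$.

### 3.3 A convex program of polynomial dimension

From now on, $\delta$ is a power of two and (10) holds. We write
$$K=K_S,\qquad\eta=\tau\,2^{-S-7K},\qquad u^-=u_*-\delta.$$
In this subsection, "polynomial" means polynomial in $L+S+\log(1/\delta)$.

#### 3.3.1 Trial functions

We join local polynomials by a partition of unity, as in [18]. Let $\varphi_a=(1-|z-z_a|^2/r_a^2)^3$ on $D_a$, extended by zero, and put $\chi_a=\varphi_a/\sum_{a'}\varphi_{a'}$. On $Y_S$, the denominator is at least $(3/4)^3$. Hence $\chi_a$ is $C^2$ there, with norm at most $2^{O(S)}|\mathcal A_S|^{O(1)}$. The trial functions are
$$u_c=\sum_{a\in\mathcal A_S}\chi_a\,U_a\Bigl(\frac{z-z_a}{r_a}\Bigr). \tag{11}$$
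Here $U_a$ is a real polynomial of degree at most $J$ in the real and imaginary parts of its argument, and $c\in\mathbb R^M$ lists the coefficients of all the $U_a$.

Let $c^0$ correspond to the Taylor polynomials of $u^-$ at the centers $x_a$. By Propositions 3(b) and 7(a), their scaled coefficients of degree $j\ge1$ are at most $4\cdot25^{-j}$ in modulus. Since $\sum_a\chi_a=1$ on $Y_S$,
$$\|u_{c^0}-u^-\|_{C^2(Y_S)}\le2^{-J}2^{O(S)}|\mathcal A_S|^{O(1)}.$$
We fix a polynomially bounded $J$ for which this bound is at most $\eta/2$. Then $M$ is polynomially bounded. Formula (11) also gives a computable integer $H\ge1$, of polynomial bit size, such that
$$\|u_c\|_{C^2(Y_S)}\le H\|c\|_2. \tag{12}$$

#### 3.3.2 The feasible set

To make the constraints semialgebraic, we replace the exponential by a rational polynomial $E$ with
$$\mathrm e^y\le E(y)\le\mathrm e^y+\eta\qquad(|y|\le K+2). \tag{13}$$
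We take an even-degree Taylor polynomial of the exponential, of degree $O(K+\log(1/\eta))$, and add $\eta/2$. Such Taylor polynomials are positive on $\mathbb R$, and their second derivatives are of the same kind. Thus $E$ is positive and convex.

Let $\mathcal C$ be the set of $c\in\mathbb R^M$ satisfying
$$
\begin{aligned}
\|c\|_\infty&\le K+2,\\
|u_c|&\le K+2&&\text{on }Y_S,\\
E(u_c)^2-\Delta u_c&\le0&&\text{on }Y_S,\\
\sqrt{\beta_p^2+\varrho^{2\sigma_p}E(u_c)^2}-\varrho\partial_\varrho u_c-\sigma_p&\le2\tau&&\text{on the boundary of }Y_S.
\end{aligned}\tag{14}
$$

**Proposition 9.** *The set $\mathcal C$ is compact and convex, and has the following properties.*

*(a) Every $c\in\mathcal C$ satisfies $u_c\le u_*+(S+1)\delta$.*

*(b) It contains the ball of radius $\epsilon:=\eta/(2H)$ about $c^0$.*

*(c) It has an oracle as in Theorem 6 that runs in polynomial time.*

*Proof.* The map $c\mapsto u_c$ is linear, and $E$ is positive and convex. Hence each left-hand side in (14) is a continuous convex function of $c$. Statement (a) follows from (13) and Proposition 8.

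For (b), let $\|c-c^0\|_2\le\epsilon$. Then $\|u_c-u^-\|_{C^2(Y_S)}\le\eta$. The first two constraints follow from Proposition 7(c) and the bound on the Taylor coefficients. By (13),
$$E(u_c)\le\mathrm e^{u^-}+4\mathrm e^K\eta.$$
Since $1-\mathrm e^{-2\delta}\ge\delta$, we obtain
$$E(u_c)^2-\Delta u_c\le(\mathrm e^{-2\delta}-1)\mathrm e^{2u_*}+26\mathrm e^{2K}\eta\le-\delta\mathrm e^{-2K}+26\mathrm e^{2K}\eta\le0.$$
On the boundary, the vector field $\varrho\partial_\varrho$ has length $\varrho^{\sigma_p}\le2^S$. The last expression in (14) is therefore at most
$$\mathcal Bu^-+6\cdot2^S\mathrm e^K\eta\le\mathcal Bu_*+\tau\le2\tau.$$

For (c), let $y\in\mathbb Q^M$. If $y$ violates the first constraint, a signed coordinate vector separates it from $\mathcal C$. Otherwise, we check the other constraints on each chart $D_a$, using the coordinate $z$.

The intersection of two discs is connected. Hence a point of $D_a$ lies in $D_{a'}$ exactly when $a'$ is adjacent to $a$ and $|z-z_{a'}|<r_{a'}$. These inequalities have polynomially many realizable sign patterns. On each pattern, $u_y$ and its derivatives up to order two are explicit rational functions of polynomial degree and bit size. Theorem 5 therefore decides whether a constraint is violated somewhere, and if so returns an algebraic point of violation. The boundary constraint is tested separately on each boundary circle, with one extra variable for the square root.

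If there is no violation, then $y\in\mathcal C$. Otherwise, write the violated constraint at the returned point as $\Phi(c)\le0$, splitting the absolute value into two linear constraints. The function $\Phi$ is convex and differentiable, so
$$\nabla\Phi(y)\cdot(c-y)\le\Phi(c)-\Phi(y)<0\qquad(c\in\mathcal C).$$
In particular, $\nabla\Phi(y)\ne0$ by (b). Its entries are explicit algebraic numbers of polynomial degree and bit size. We normalize it in the maximum norm and approximate it by a rational vector of norm one, with error at most $\epsilon'/(2M(K+2))$ in each entry. Since $\|c-y\|_1\le2M(K+2)$, this is a valid answer. ∎

### 3.4 Polynomial complexity of Algorithm 1

Call $x=(z,w)\in Y$ **admissible** if $z\in\mathbb Q(\mathrm i)$ and $w$ is specified by an isolating rectangle among the roots of $P(z,\cdot)$. We write $L_x$ for the length of this description.

> **Algorithm 1** Evaluation of the hyperbolic metric
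>
> **Input:** Data as in Assumption 1, an admissible point $x$, and an integer $N\ge1$.
> **Output:** An approximation of $u_*(x)$.
>
> 1. For $\delta=2^{-1},2^{-2},\dots$, let $S$ be the least integer such that (10) holds and $x\in Y_S$. Stop when $(S+2)\delta\le2^{-N}$.
> 2. Construct $\mathcal A_S$, the trial functions (11) and the polynomial $E$.
> 3. Apply Theorem 6 to the set (14), with $\Lambda(c)=u_c(x)$ and $\epsilon=\eta/(2H)$, to obtain $y$.
> 4. Return $u_y(x)$.

We can now state our first main result.

**Theorem 10.** *Under Assumption 1, Algorithm 1 computes $u_*(x)$ to $N$ bits in $(L+L_x+N)^{O(1)}$ bit operations.*

The vector $c^0$ occurs only in the analysis. The algorithm does not need a feasible starting point.

*Proof.* Root bounds show that $|\log d(z(x))|$ is polynomially bounded in $L+L_x$. For $\delta=2^{-j}$, the integer in step 1 therefore satisfies
$$S\le kj+(L+L_x)^{O(1)}.$$
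Thus step 1 ends with polynomially bounded $j$ and $S$. The dimension $M$ and the bit sizes of $K$, $\epsilon$ and the rational form $\Lambda$ are then polynomially bounded too. Proposition 9 and Theorem 6 give the claimed running time.

The point $y$ is within $\epsilon$ of $\mathcal C$. By Proposition 9(a) and (12),
$$u_y(x)\le u_*(x)+(S+1)\delta+\eta/2.$$
By Proposition 9(b) and Theorem 6,
$$u_y(x)\ge u_{c^0}(x)-\epsilon\ge u_*(x)-\delta-\eta.$$
Since $\eta\le\delta$, the error is at most $(S+2)\delta\le2^{-N}$. ∎

## 4 Computation of the uniformization

The remaining data of the uniformization can be recovered from values of the metric. Each step below loses only polynomially many bits.

### 4.1 Local inverses of the covering map

**Proposition 11.** *Let $x$ be admissible, $z_0=z(x)$ and $d=d(z_0)$. All partial derivatives of $u_*$ at $x$ of order at most $j$ can be computed to $N$ bits in time $(L+L_x+N+j)^{O(1)}$. The values $F_x(z)$ and $f_x(z)$ can be computed to $N$ bits in polynomial time for any given $z\in\mathbb Q(\mathrm i)$ with $|z-z_0|\le d/4$.*

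*Proof.* A mixed forward difference quotient of order at most $j$, with dyadic step $h$, is an average of the corresponding derivative over points within distance $jh$ of $z_0$. Suppose that $jh\le d/2$. Proposition 3(b), applied at the points within this distance, bounds the derivatives of the next order by
$$4\,(j+1)!\,\max(1,8/d)^{j+1}.$$
Hence a step with polynomially bounded $|\log h|$ makes the discretization error at most $2^{-N-1}$. Errors in the function values are amplified by at most $\max(1,2/h)^j$. Theorem 10 supplies sufficiently accurate values at the $O(j^2)$ grid points, taken on the sheet through $x$.

By (6) and Cauchy's estimates, truncating the series for $F_x$ after $j$ terms gives an error of at most $3\cdot2^{-j}$ on $|z-z_0|\le d/4$. Finally,
$$f_x(z)=\tfrac12\mathrm e^{u_*(x)}\int_{z_0}^z\exp F_x(\zeta)\,d\zeta,$$
where $|F_x|\le3$ and the prefactor is at most $1/d$. Replacing $F_x$ and the exponential by Taylor polynomials of degree $O(N)$ reduces this to the integral of a polynomial. ∎

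### 4.2 The uniformizing equation and its accessory parameters

The next theorem gives equation (3) as a global algebraic formula, in every genus.

**Theorem 12.** *Under Assumption 1, there is a unique polynomial $A\in\mathbb C[z,w]$ with $\deg_wA<k$ such that*
$$Q=\frac{A(z,w)}{R(z)^2P_w(z,w)}\quad\text{on }Y.$$
*It satisfies $\deg_zA\le\deg_zP+2\deg R-2$, and its coefficients can be computed to $N$ bits in $(L+N)^{O(1)}$ bit operations.*

*Proof.* For $z\notin B$, let $w_1,\dots,w_k$ be the distinct roots of $P(z,\cdot)$. By Lagrange interpolation, the only possible choice is
$$A(z,w)=R(z)^2\sum_{j=1}^kQ(z,w_j)\frac{P(z,w)}{w-w_j}. \tag{15}$$
Its coefficients with respect to $w$ are single-valued holomorphic functions on $\mathbb C\setminus B$.

Write $P=\sum_iP_i(z)w^i$. The coefficient of $w^n$ in $P/(w-w_j)$ is
$$\sum_{i>n}P_i(z)w_j^{i-n-1},$$
which for $w_j\ne0$ also equals $-\sum_{i\le n}P_i(z)w_j^{i-n-1}$. Using the first form when $|w_j|\le1$ and the second otherwise bounds it by $\sum_i|P_i(z)|$.

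Proposition 3(a) gives $|Q|\le6/d(z)^2$. Hence the coefficients in (15) are bounded near $B$ and grow at most like $|z|^{\deg_zP+2\deg R-2}$ at infinity. They are therefore polynomials of the stated degree.

To compute them, evaluate (15) at sufficiently many of the points $z=2^\ell,2^\ell+1,\dots$, none of which lies in $B$. The values of $Q$ come from (5) and Proposition 11. Then interpolate in $z$. The interpolation matrix is rational, with polynomial dimension and bit size, and so is its inverse. Polynomial working precision thus suffices. ∎

Specializing to the sphere gives a polynomial-time solution of the classical accessory parameter problem.

**Corollary 13.** *Let any finite set of algebraic points of the sphere be given, with orders satisfying (2). All accessory parameters $\mu_b$ in (4) can be computed to $N$ bits in time polynomial in $N$ and the length of the input.*

*Proof.* Take $P=w$. Let $R$ be the squarefree part of the product of $z$ and the minimal polynomials of the finite marked points, and give all additional points order $1$. Theorem 12 computes $Q=A/R^2$. With $R_b=R/(z-b)$, we have
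$$\mu_b=(A/R_b^2)'(b).$$
This is a linear form in the coefficients of $A$. Its weights are explicit algebraic numbers of polynomial degree and bit size, because $R_b(b)=R'(b)\ne0$. ∎

### 4.3 Generators of the Fuchsian group

The group is determined only up to conjugation. We fix a chart $a_0\in\mathcal A_{S_0}$ and normalize $\Pi$ so that $f_{x_{a_0}}$ is a branch of $\Pi^{-1}$.

**Theorem 14.** *Under Assumption 1, one can compute to $N$ bits, in $(L+N)^{O(1)}$ bit operations, a list of matrices in $\mathrm{SU}(1,1)$ whose Möbius transformations generate $\Gamma$. The exact matrices do not depend on $N$. For every admissible $x$, a point of $\Pi^{-1}(x)$ can be computed to $N$ bits in $(L+L_x+N)^{O(1)}$ bit operations.*

*Proof.* Write $f_a=f_{x_a}$ and $F_a=F_{x_a}$. If $a$ and $a'$ are adjacent, Proposition 7(a) gives
$$100r_{a'}\le d(z_{a'})\le201r_a+r_a+r_{a'}.$$
Thus $r_{a'}<3r_a$ and $|z_{a'}-z_a|<4r_a$. In particular, $D_{a'}$ lies in the domain of $f_a$.

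On $D_{a'}$, we have $f_a=T_{aa'}\circ f_{a'}$ for an automorphism $T_{aa'}$ of $\mathbb D$. Put $\omega=f_a(z_{a'})$ and $\theta=\operatorname{Im}F_a(z_{a'})$. The normalization of $f_{a'}$ shows that
$$T_{aa'}=\frac1{\sqrt{1-|\omega|^2}}\begin{bmatrix}\mathrm e^{\mathrm i\theta/2}&\omega\,\mathrm e^{-\mathrm i\theta/2}\\ \bar\omega\,\mathrm e^{\mathrm i\theta/2}&\mathrm e^{-\mathrm i\theta/2}\end{bmatrix}.$$
Schwarz's lemma gives $|\omega|\le1/25$, so this matrix has norm at most $2$. It is computable by Proposition 11.

Analytic continuation of $f_{a_0}$ along a path $a_0,a_1,\dots,a_n$ in the adjacency graph gives
$$T_{a_0a_1}\cdots T_{a_{n-1}a_n}\circ f_{a_n}, \tag{16}$$
which is again a branch of $\Pi^{-1}$. For a closed path, the product therefore belongs to $\Gamma$.

Conversely, $\Pi^{-1}(Y)$ is the disc with a discrete set removed, so it is connected. Every element of $\Gamma$ thus arises by continuation along a loop in $Y$. Such a loop can be deformed into $Y_{S_0}$ and then followed by a chain of charts. Hence the products along closed paths in the graph of $\mathcal A_{S_0}$ exhaust $\Gamma$.

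Choose a spanning tree of this graph. Since $T_{a'a}=T_{aa'}^{-1}$ as transformations, the products along its fundamental cycles, based at $a_0$, generate $\Gamma$. There are polynomially many of these cycles, each of length $n\le2|\mathcal A_{S_0}|$. Forming a product of length $n$ loses $O(n)$ bits.

For the last assertion, choose a polynomially bounded $S$ with $x\in Y_S$. Join $a_0$ by a simple path to a chart of $\mathcal A_S$ containing $x$, and evaluate (16) at $x$ using Proposition 11. ∎

## 5 Concluding remarks

We have shown that the hyperbolic metric, the uniformizing equation, the Fuchsian group and the inverse of the covering map of an algebraic curve are computable in deterministic polynomial time. The bounds are uniform in the genus, the signature and the number field.

The result is a complexity bound. We have not optimized its exponent or implemented the algorithm, and the general-purpose tools in Theorems 5 and 6 are unlikely to be efficient in practice. A natural next step is to use a low-precision version of (14) to initialize Newton's method for the accessory parameters. Another is to allow arbitrary cone angles. The program (14) remains convex in that case, but local developing maps need not be univalent, so Section 2 would require different arguments.
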